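\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\ld}{\mathrm{load}}
\newcommand{\sk}{\mathrm{slack}}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\cF}{\mathcal F}
\title{Fully Dynamic Set Cover:\\ Near-Optimal Approximation with Worst-Case Guarantees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A fully dynamic set cover algorithm maintains a cheap cover while elements are inserted and deleted. Recent algorithms bound both the \emph{recourse} and the \emph{update time} in the worst case, but for general set systems they lose a factor of at least two against the offline ratios $\ln n$ and $f$. (Here $n$ bounds the number of elements and $f$ their frequency.) We remove this loss. For weighted set cover and every fixed $\eps>0$, we give deterministic algorithms with the following worst-case guarantees:
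\begin{itemize}
\item[-] ratio $(1+\eps)\ln n$, recourse $O(1)$ and update time $O(f\log n)$;
\item[-] ratio $(1+\eps)f$, recourse $O(f^4)$ and update time $O(f^5)$, independent of $n$ and of the costs;
\item[-] ratio $(1+\eps)f$, recourse $O(\min\{\log n,\log 2C\})$ and update time $O(f\log n)$, where $C$ is the aspect ratio of the costs.
\end{itemize}
In particular, a $(2+\eps)$-approximate weighted vertex cover can be maintained in constant worst-case time per update.
\end{abstract}

\part{Extended Abstract}

\section{Introduction}

An instance of \emph{set cover} consists of $n$ elements and $m$ sets with positive costs, and asks for a cheapest subfamily that covers every element. If each element lies in at most $f$ sets, the classical algorithms achieve ratios of about $\ln n$ and $f$. The first is optimal unless $\mathrm P=\mathrm{NP}$ \cite{DS14}, and the second is optimal under the Unique Games Conjecture \cite{KR08}.

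In the \emph{dynamic} problem, each update inserts or deletes one element. An algorithm is judged by its approximation ratio, its \emph{recourse} (the number of sets that enter or leave the solution in an update) and its \emph{update time}. Bhattacharya, Cen and Panigrahi \cite{BCP26}, and independently Solomon and Uzrad \cite{SU26}, first obtained small worst-case recourse together with small worst-case update time. Both keep an old and a new solution in the output while passing from one to the other, which doubles the ratio. The closing section of \cite{BCP26} raises the following questions, among others.
\begin{itemize}
\item \textbf{Q1:} Are small worst-case recourse and update time compatible with the ratios $(1+\eps)\ln n$ and $(1+\eps)f$? Are they attainable with arbitrary costs?
\item \textbf{Q2:} In the low frequency regime, can the dependence on $n$ be removed from the worst-case bounds?
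\end{itemize}
Our three theorems address these questions. All algorithms are deterministic, all bounds are \textbf{worst-case}, the costs are arbitrary, and $0<\eps<1$.

\begin{theorem}\label{thm:ln}
A $\big((1+\eps)\ln n+O(1/\eps)\big)$-approximate set cover can be maintained with recourse $2^{O(1/\eps^2)}$ and update time $2^{O(1/\eps^2)}f\log n$.
\end{theorem}

For fixed $\eps$, the additive term disappears after halving $\eps$. (If $3\le n\le n_0(\eps)$, recompute an optimum by dynamic programming.) So the ratio is $(1+\eps)\ln n$, the recourse is constant, and the update time is $O(f\log n)$.

\begin{theorem}\label{thm:local}
A $(1+\eps)f$-approximate set cover can be maintained with recourse $O(f^4/\eps^2)$ and update time $O(f^5/\eps^2)$.
\end{theorem}

\begin{theorem}\label{thm:periodic}
A $(1+\eps)f$-approximate set cover can be maintained with update time $O(\eps^{-5}f\log n)$ and recourse $O(\eps^{-4}\min\{\log n,\log 2C\})$, where $C$ is the ratio of the largest to the smallest cost.
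\end{theorem}

The setting of \cite{BCP26} is $C=1$. There, Theorems~\ref{thm:ln} and~\ref{thm:periodic} improve all three parameters of both of its main theorems.

\subsection{Prior Work}

\begin{table}[h]
\centering\small
\begin{tabular}{lllll}
\toprule
Ratio & Costs & Recourse & Update time & Paper\\
\midrule
$(1+\eps)f$ & any & $O(m)$ & $O(f\log n)$ & \cite{SUZ24}\\
$O(f)$ & unit & $O(\log n)$ & $O(f\log^3n)$ & \cite{BCP26}\\
$(2+\eps)f$ & any & $O(fC)$ & $O(f\log n+fC)$ & \cite{SU26}\\
$(1+\eps)f$ & any & $O(f^4)$ & $O(f^5)$ & \textbf{Theorem~\ref{thm:local}}\\
$(1+\eps)f$ & any & $O(\min\{\log n,\log 2C\})$ & $O(f\log n)$ & \textbf{Theorem~\ref{thm:periodic}}\\
\midrule
$(1+\eps)\ln n$ & any & $O(m)$ & $O(f\log n)$ & \cite{SUZ24}\\
$O(\log n)$ & unit & $O(\log n)$ & $O(f\log^3n)$ & \cite{BCP26}\\
$(2+\eps)\ln n$ & any & $O(C)$ & $O(f\log n+C)$ & \cite{SU26}\\
$O(\log n)$ & $C\le\mathrm{poly}(n)$ & $O(\log^2n)$ & $f\,\mathrm{polylog}(fn)$ & \cite{BCFP26}\\
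$O(\log n)$ & any & $O(1)$ & $O(f\log n)$ & \cite{PS26}\\
$(1+\eps)\ln n$ & any & $O(1)$ & $O(f\log n)$ & \textbf{Theorem~\ref{thm:ln}}\\
\bottomrule
\end{tabular}
\caption{Worst-case bounds for fixed $\eps$. Recourse $O(m)$ is the trivial bound.}
\end{table}

\paragraph{Low Frequency Regime.} Update times independent of $n$ are known with amortization. Examples are $O(1/\eps^2)$ for $(2+\eps)$-approximate unweighted vertex cover \cite{BK19} and $O(f^2/\eps^3+f\eps^{-2}\log C)$ for $(1+\eps)f$-approximate set cover \cite{BHNW21}, where the dependence on $f$ was later reduced \cite{BSZ25}. Polylogarithmic worst-case time was obtained for vertex cover in \cite{BHN17} and for set cover in \cite{BHNW21,SUZ24}. To our knowledge, Theorem~\ref{thm:local} is the first worst-case time bound independent of $n$ for these problems, even for $f=2$ and unit costs.

\paragraph{High Frequency Regime.} Gupta, Krishnaswamy, Kumar and Panigrahi \cite{GKKP17} obtained ratio $O(\log n)$ with constant worst-case recourse in exponential time. The closest result to Theorem~\ref{thm:ln} is that of Paul and Solomon \cite{PS26}, who reach update time $O(f\log n)$ for arbitrary costs. They report a ratio of about $50\ln n$ and leave $(1+\eps)\ln n$ open. Theorem~\ref{thm:ln} settles this question.

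\subsection{Organization of the Rest of the Paper}

Section~\ref{sec:prelim} fixes the model, and Section~\ref{sec:overview} outlines the ideas and their sources. Part~\ref{part:ln} proves Theorem~\ref{thm:ln}. Part~\ref{part:f} proves Theorems~\ref{thm:local} and~\ref{thm:periodic}. The three proofs are independent, and each has its own notation.

\section{Preliminaries}\label{sec:prelim}

The sets and their costs $c(s)\in[1,C]$ are fixed. Initially no element is \emph{live}. Each \emph{time-step} inserts an element, given with its list of at most $f$ sets, or deletes one. A reinserted element is treated as new, and at most $n\ge2$ elements are live at once. We write $\OPT$ for the least cost of covering the live elements, $\sigma(e)$ for a cheapest set containing $e$, and $\mu(e)$ for its cost. For a vector $y$ on elements, $y(A)=\sum_{e\in A}y_e$, and $|y|$ is the sum of all entries. An algorithm may hold several \emph{copies} of a set. Its output consists of the sets with at least one copy, which counters keep track of.

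We use a word RAM in which a cost and an index fit in $O(1)$ words. Arrays indexed by sets and levels are initialized lazily. A subset of $O(\log nC)$ levels is stored as a bit mask, so its extreme members are found in constant time. Throughout, $\delta=\Theta(\eps)$ is sufficiently small, $K=1/\delta$ is a power of two, and $\gamma$ is a sufficiently large absolute constant. Constants hidden in $O(\cdot)$ are absolute.

\section{Technical Overview}\label{sec:overview}

The factor two cannot be removed by a general transformation: it is the hardness threshold for reconfiguring one given cover into another \cite{HO24}. We therefore choose consecutive solutions so that they are easy to connect.

\paragraph{Exchanging few bands at a time.} Cut the greedy algorithm into \emph{bands}, each responsible for prices within a large constant factor $\rho$. A band costs about $\ln\rho\cdot\OPT$ and passes its uncovered elements to the next band. To rebuild a band, we compute its new sets but do not buy them yet. We first make the higher bands serve the leftovers of \emph{both} the old and the new sets. This costs only $O(\OPT)$ more per band. The band can then be exchanged on its own, and the scheduler keeps simultaneous exchanges $K$ bands apart. So only a $\delta$ fraction of the solution is ever doubled. A rebuild disturbs the next band, but one unit of work there repairs $\rho$ times more cost, so cascades shrink geometrically.

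We give the elements level-dependent weights, an idea of \cite{GKKP17}. Paul and Solomon \cite{PS26} bounded these weights below by $1/\log n$, charged time and recourse to one budget, and gave priority to the highest level. We use all three devices. Rebuilding in the background follows \cite{BHNW21,SUZ24}.

\paragraph{Constant update time.} We maintain a dual solution organized in levels, as in \cite{BHN17,BK19}, but consecutive levels differ by a factor $\rho\gg f^2$. A repair at one level creates repairs only at strictly higher levels, and on average fewer than one. Repairs are queued and the highest is served first. A level then waits for a time that is small compared with the number of elements above it, so the backlog is small compared with the dual objective.

\paragraph{Slowly moving duals.} If the dual solution changes slowly, old and new sets are nearly tight at the same time. One dual then pays for their union, and nothing is doubled. We obtain such a dual by fading pieces in and out on geometrically spaced clocks. Layers of geometrically decreasing size also appear in dynamic submodular optimization \cite{LMNTZ20}. Installing sets gradually is the approach of \cite{BCP26,SU26}.

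\section{Closing Remarks}

For fixed $\eps$, the ideal statement is ratio $(1+\eps)\min\{\ln n,f\}$, constant recourse and update time $O(f\log n)$, for arbitrary costs. We prove it for the ratio $\ln n$, and for the ratio $f$ when $f$ or $C$ is bounded. We do not prove it when both are unbounded and $f<\ln n$. There our recourse is $O(f^4)$ or $O(\min\{\log n,\log 2C\})$. The $O(f)$ update time asked for in \cite{BCP26} also remains open, as does a polynomial dependence on $1/\eps$ in Theorem~\ref{thm:ln}.

\part{The $(1+\eps)\ln n$ Approximation}\label{part:ln}

\section{The Band Algorithm}

Let $\rho=4^K$, $\theta_i=\rho^i$ for $i\in\mathbb Z$, and $L=\lceil\log_2n\rceil$. Define $h(e)$ by $\theta_{h(e)-1}<\mu(e)\le\theta_{h(e)}$. The \emph{range} of $e$ consists of the \emph{bands} $h(e)-L,\dots,h(e)$. Put
\[
w_i(e)=\max\{2^{i-h(e)},1/L\}\quad\text{for $i$ in the range of $e$,}
\]
and $w_i(e)=0$ otherwise. Then $\sum_iw_i(e)\le4$, and $w_i(e)\le2w_{i-1}(e)$ when both are positive. A set containing an element with $w_i(e)>0$ costs more than $\theta_{i-1}$.

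\subsection{Bands and Updates}

Band $i$ stores a list $I_i$ of live elements whose range contains $i$, and a collection $H_i$ of copies of sets. Let $O_i$ be the sublist of $I_{i+1}$ formed by the elements whose range contains $i$. These are the elements that band $i$ \emph{passes on}. Every element of $I_i\setminus O_i$ has a \emph{recorded} copy in $H_i$ that contains it.

An inserted element $e$ joins $I_i$ for all $i$ in its range, and a copy of $\sigma(e)$ is added and recorded in band $h(e)$. A deleted element is removed from all lists.

Band $i$ also stores a \emph{value} $Y_i$ and a \emph{damage} $D_i$, both initially zero. The damage grows
\begin{itemize}
\item[-] by $\theta_iw_i(e)$ when any element $e$ is inserted or deleted;
\item[-] by $\theta_{i-1}w_i(e)$ when band $i-1$ adds $e$ to $I_i$ or removes it;
\item[-] by $c(s)$ when band $i-1$ adds a copy of $s$ to $H_i$.
\end{itemize}
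The band is \emph{idle} if it has no job in progress and $D_i\le\delta Y_i$. Otherwise it is \emph{busy}.

\subsection{Jobs}

A \emph{job} rebuilds one band $i$. It consists of two \emph{blocks}.

\paragraph{Prepare block.}
\begin{enumerate}
\item Set $D_i=0$, and call the copies now in $H_i$ \emph{old}. Scan $I_i$, and let $U$ consist of the elements found that were inserted before the job began.
\item Fix thresholds $\theta_{i-1}=p_0<\dots<p_r=\theta_i$ with $p_{l+1}\le(1+\delta)p_l$ and $r=O(K^2)$. For $l=0,\dots,r$, make one pass over the sets meeting $U$. Select $s$ if $c(s)\le p_l\,w_i(s\cap U')$, where $U'$ is the part of $U$ not covered by the sets selected so far. Let $X$ be the selected sets and $R$ the final $U'$. Set
\[
Y_i=\theta_{i-1}w_i(U)+c(X)+\theta_iw_i(R).
\]
\item For each live $e\in R\setminus O_i$, add to $H_{i+1}$ a \emph{duplicate} of the copy recorded for $e$, making at most one duplicate of each old copy. Record it for $e$ in band $i+1$, and add $e$ to $O_i$.
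\end{enumerate}
\paragraph{Commit block.}
\begin{enumerate}\setcounter{enumi}{3}
\item Add copies of the sets of $X$ to $H_i$, and record them for $U\setminus R$. Then drop the old copies.
\item Remove from $O_i$ every element that was inserted before the job began and is not in $R$.
\end{enumerate}
Uncovered weights only decrease, so
\begin{equation}\label{eq:pass}
p_l\,w_i(s\cap U')<c(s)\quad\text{for every set $s$, after pass $l$.}
\end{equation}
Applying this to $\sigma(e)$ shows that every $e\in R$ has $h(e)>i$, as step 3 requires.

\subsection{Scheduling}

Jobs are divided into \emph{operations} that take $O(f)$ time each. An operation that changes the output adds or removes one set and counts as one unit of \emph{work}. Any other operation counts as $1/L$. After each update, we run operations until all bands are idle or the work reaches $B=\gamma K^3\rho^{K+2}$.

The next operation is chosen as follows. Let $b$ be the highest band with a block in progress, or $-\infty$ if there is none. If the highest busy band exceeds $b+K$, start its next block. Otherwise continue the block of band $b$.

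\section{Analysis of the Band Algorithm}

A \emph{moment} is a point between consecutive updates or operations.

\subsection{Properties of the Solution}

\begin{lemma}\label{lem:sched}
\begin{enumerate}
\item[(a)] Bands with a block in progress are more than $K$ apart. While a band has a job in progress, no lower band runs.
\item[(b)] Suppose all bands $\ge k$ are idle at the start of a period, and one of them is busy at every later moment of it. Then the operations of bands below $k$ in this period belong to a single block, of a band $i\ge k-K$.
\item[(c)] The output covers the live elements.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The first claim is immediate from the rule. When a block of band $i$ starts, all higher bands are idle. Bands $i+1,\dots,i+K$ cannot start a job until the block ends, and the block runs only when the bands above $i+K$ are idle.

(b) The first action is an update or an operation of band $k-1$. After it, no band below $k$ can start a block, and a block below $k-K$ cannot run. By (a), at most one block of the bands $k-K,\dots,k-1$ is involved.

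(c) By (a), only updates change $I_i$ during a job of band $i$. After step 4, each live element of $U$ is in $O_i$ or has a new recorded copy. Elements inserted during the job are untouched by steps 4 and 5. So every element of $I_i\setminus O_i$ keeps a recorded copy. A live element lies in $I_{h(e)-L}$ and not in $O_{h(e)}$, so some band has a copy containing it.
\end{proof}

\begin{lemma}\label{lem:job}
Let $y$ and $D$ be the value and damage of band $i$ just before a job. The job does $O(\rho^2)(y+D)/\theta_i$ work, and adds at most $5(y+D)$ to $D_{i+1}$.

Suppose some old duplicates are copies of sets that other bands keep in the output while the job runs. Let $D^\circ$ be $D$ minus their cost. Then the work is $O(\rho^2)(y+D^\circ)/\theta_i$, and the other old copies cost at most $y+D^\circ$.
\end{lemma}
\begin{proof}
Every change since the start of the previous job was counted as damage. So when the job starts, the cost of the other old copies, $\theta_{i-1}w_i(I_i)$ and $\theta_iw_i(O_i)$ are each at most $M=y+D^\circ$. (For the first statement take $D^\circ=D$.)

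Weights are at least $1/L$, and each duplicate arrives together with an element. Hence the lists and the old copies have $O(LM/\theta_{i-1})$ members, and $LM/\theta_{i-1}\ge1$. The job needs $O(r)=O(\rho)$ operations per member. Next, $c(X)\le\theta_iw_i(U)\le\rho M$, and each set involved costs more than $\theta_{i-1}$. So the output changes $O(\rho M/\theta_{i-1})$ times. This gives the work bound.

The new duplicates cost at most $y+D$. By \eqref{eq:pass}, the elements passed on with a duplicate of $s$ cause damage at most $2c(s)$. Step 5 causes damage at most $2(y+D)$.
\end{proof}

\subsection{Comparing a Band with the Optimum}

Fix the moment $t$ at the end of a time-step. Partition the set $A$ of live elements into parts $A_s\subseteq s$, where $s$ ranges over an optimal cover. Define
\[
g_i(p)=\sum_s\min\{c(s),p\,w_i(A_s)\},\qquad G_i=\int_{\theta_{i-1}}^{\theta_i}g_i(p)\frac{dp}p,\qquad b_i=g_i(\theta_i).
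\]
Also let $\phi_i=\theta_{i-1}|\{e\in A:h(e)-L=i\}|$ and $\Gamma_i=G_i+b_i+b_{i-1}+\phi_i$.

\begin{lemma}\label{lem:bench}
We have $\sum_iG_i\le(\ln n+O(K))\OPT$ and $\sum_i(b_i+\phi_i)=O(\delta\ln n+1)\OPT$. If the bands in $J$ are more than $K$ apart, then $\sum_{i\in J}G_i\le(\delta\ln n+O(K))\OPT$.
\end{lemma}
\begin{proof}
We have $w_i(A_s)\le n$, and $w_i(A_s)=0$ unless $\theta_i<\rho c(s)$. So $s$ contributes at most
\[
\int_0^{\rho c(s)}\min\{c(s),pn\}\,\frac{dp}p=c(s)(1+\ln(\rho n))
\]
to $\sum_iG_i$. It contributes at most $c(s)$ to $b_i$ in each of the at most $\log_\rho n+2$ bands with $c(s)/n\le\theta_i<\rho c(s)$, and at most $2c(s)$ in all lower bands together. In the same way, $\sum_{i\in J}b_i\le(\delta\log_\rho n+O(1))\OPT$. Now use $G_i\le b_i\ln\rho$ and $K\le\ln\rho\le2K$. Finally, an element contributes at most $\mu(e)/\rho^L\le\OPT/n$ to $\sum_i\phi_i$.
\end{proof}

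Suppose band $j$ is idle at a moment $\tau\le t$. Let $\alpha_j(\tau)$ be the damage it receives from updates between $\tau$ and $t$, and put
\[
E_j(\tau)=\delta Y_j(\tau)+\alpha_j(\tau).
\]
A job of band $j$ is \emph{$\tau$-recent} if it is the last one before $\tau$ or starts after $\tau$. (We regard each band as having run an empty job initially.)

\begin{lemma}\label{lem:est}
Let band $j$ be idle at $\tau$ and band $j-1$ be idle at $\tau'\le\tau$. Write $E=E_j(\tau)$ and $E'=E_{j-1}(\tau')$.
\begin{enumerate}
\item[(a)] From $\tau$ to $t$ we have $\theta_jw_j(O_j)\le2b_j+3E$. Apart from the cost of duplicates, a job in this period adds $O(b_j+E)$ to $D_{j+1}$.
\item[(b)] Every $\tau$-recent job has value $O(\Gamma_j+E+E')$, and
\[
c(X)\le(1+\delta)G_j+O(b_{j-1}+\phi_j+E+E').
\]
\item[(c)] $E\le O(\delta)(\Gamma_j+E')+2\alpha_j(\tau)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The updates since the start of a $\tau$-recent job cause damage at most $E$. In particular, $\theta_jw_j(U\setminus A)\le E$ for such a job. By \eqref{eq:pass}, $\theta_jw_j(R\cap A)\le b_j$. Thus $\theta_jw_j(R)\le b_j+E$.

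(a) The list $O_j$ is contained in the union of three sets: the set $R$ of the last completed job, the set $R$ of the job in progress, and the elements inserted since the former began. A job adds only elements of its own $R$ to $O_j$, and removes only elements of $O_j$.

(b) The list $I_j$ consists of $O_{j-1}$ and the elements whose range starts at $j$. By (a) for band $j-1$, from $\tau$ to $t$ we have $\theta_{j-1}w_j(I_j)\le4b_{j-1}+6E'+\phi_j+E$. This bounds $\theta_{j-1}w_j(U)$ for jobs that start after $\tau$. For the last job before $\tau$, add $D_j(\tau)\le E$.

Give each element covered by $X$ a \emph{price}: the cost of the set that first covered it, divided by the weight that set newly covered. Then
\[
c(X)=\int_0^{\theta_j}w_j(\{e:\text{the price of $e$ exceeds }p\})\,dp .
\]
For $p<\theta_{j-1}$, the integrand is at most $w_j(U)$. For $p_l\le p<p_{l+1}$, the elements in question were uncovered after pass $l$. By \eqref{eq:pass}, their weight is at most $(1+\delta)g_j(p)/p+w_j(U\setminus A)$. Hence $c(X)\le\theta_{j-1}w_j(U)+(1+\delta)G_j+E$, and both claims follow.

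(c) Apply (b) to $Y_j(\tau)$ and rearrange.
\end{proof}

\subsection{Lifetime Bounds}

Let $\tau_k\le t$ be the last moment at which all bands $\ge k$ are idle, and let $a_k$ be the number of updates since then. Note that $\tau_{k-1}\le\tau_k$. Put $E_k=E_k(\tau_k)$ and $Z_k=\Gamma_k+E_k+E_{k-1}$. All series below converge, since only finitely many bands are ever used.

\begin{lemma}\label{lem:life}
$\displaystyle\theta_ka_k\le\delta^2\Big(\sum_{j>k}\rho^{k-j}\Gamma_j+\sum_{i=k-K}^{k}Z_i\Big)$.
\end{lemma}
\begin{proof}
Each of the $a_k$ updates was followed by at least $B$ units of work. We bound the work done since $\tau=\tau_k$.

Put $Z^*_k=Z_k$, and $Z^*_j=\Gamma_j+E_j(\tau)+E_{j-1}(\tau)$ for $j>k$. Since $\sum_iw_i(e)\le4$, we have $\sum_{j>k}\alpha_j(\tau)/\theta_j\le4a_k$. Dividing Lemma~\ref{lem:est}(c) by $\theta_j$ and summing over $j>k$ gives
\[
\sum_{j\ge k}\frac{Z^*_j}{\theta_j}=O(\Xi),\qquad\text{where }\ \Xi=a_k+\frac{Z_k}{\theta_k}+\sum_{j>k}\frac{\Gamma_j}{\theta_j}.
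\]

Call a duplicate \emph{foreign} if band $k-1$ created it after $\tau$, or if it duplicates a foreign one. By Lemma~\ref{lem:sched}(b), the job that created the foreign duplicates in band $k$ has not begun its commit block. So band $k-1$ keeps all these sets in the output until $t$.

The foreign duplicates reach band $k$ within one block, during which band $k$ cannot start a job. Its next job treats all of them as old. By induction, each band $j\ge k$ has at most one \emph{exceptional} job, meaning one with foreign old copies.

Let $S_j$ be $D_j(\tau)$ plus all damage received by band $j$ since $\tau$, excluding the cost of foreign duplicates. Lemma~\ref{lem:sched}(b) and Lemma~\ref{lem:est}(a) give $S_k=O(Z_k)$. Apply Lemma~\ref{lem:job} to the jobs of band $j\ge k$ that start after $\tau$, excluding the foreign duplicates. Their values of $D^\circ$ sum to at most $S_j$. There are two kinds of job.
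\begin{itemize}
\item[-] A job that is not exceptional has $y<D^\circ/\delta$. It causes damage $O(D^\circ/\delta)$.
\item[-] The exceptional job has $y=O(Z^*_j)$ by Lemma~\ref{lem:est}(b). Its non-foreign duplicates cost at most $y+D^\circ$. The other damage it causes is $O(Z^*_j)$ by Lemma~\ref{lem:est}(a).
\end{itemize}
Therefore $S_{j+1}\le E_{j+1}(\tau)+O(KS_j+Z_j^*)$. As $\rho\gg K$, dividing by $\theta_{j+1}$ and summing yields $\sum_{j\ge k}S_j/\theta_j=O(\Xi)$. The work of band $j$ is $O(\rho^2)(KS_j+Z^*_j)/\theta_j$. So the bands $\ge k$ do $O(K\rho^2\Xi)$ work in total.

The remaining work lies in one block of a band $i\in[k-K,k-1]$, whose job started after $\tau_i$. The estimates above, with $i$ in place of $k$, give $y+D^\circ=O(Z_i)$ for this job. Its work is thus $O(\rho^2)Z_i/\theta_i$. Altogether,
\[
Ba_k\le O(K\rho^2)\Big(a_k+\sum_{j>k}\frac{\Gamma_j}{\theta_j}+\frac{\rho^K}{\theta_k}\sum_{i=k-K}^kZ_i\Big).
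\]
The choice of $B$ completes the proof.
\end{proof}

\subsection{Approximation Factor}

We have $\alpha_k(\tau_k)\le\theta_ka_k$. Summing Lemma~\ref{lem:est}(c) and Lemma~\ref{lem:life} over $k$ gives $\sum_kE_k=O(\delta)\sum_k(\Gamma_k+E_k)$. By Lemma~\ref{lem:bench},
\begin{equation}\label{eq:err}
\sum_kE_k=O(\delta)\sum_k\Gamma_k=O(\delta\ln n+1)\OPT.
\end{equation}

Consider the copies in band $k$ at time $t$. A duplicate received after $\tau_k$ is a copy of a set still held by band $k-1$, so we need not count it. Each other copy is of one of three kinds:
\begin{itemize}
\item[-] it belongs to the set $X$ of the last completed job;
\item[-] it is a set $\sigma(e)$, or a duplicate received before $\tau_k$, and was added since that job began; these cost at most $E_k$ in total;
\item[-] it belongs to the set $X$ of a job whose commit block is in progress.
\end{itemize}
Both jobs are $\tau_k$-recent. The set $J$ of bands with a commit block in progress has gaps larger than $K$. By Lemma~\ref{lem:est}(b), the output costs at most
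\[
(1+\delta)\Big(\sum_kG_k+\sum_{k\in J}G_k\Big)+O\Big(\sum_k(b_k+\phi_k+E_k)\Big).
\]
By Lemma~\ref{lem:bench} and \eqref{eq:err}, this is $\big((1+O(\delta))\ln n+O(K)\big)\OPT$.

\subsection{Recourse and Update Time}

An update itself adds at most one set and takes $O(f+L)$ time. The lists are doubly linked and carry insertion times, so a scan can skip later arrivals and survive deletions. A job builds the incidence lists of $U$ in an array private to its band. It keeps the uncovered weight of each set meeting $U$, which costs $O(f)$ time per covered element. A bit mask of the busy bands and a stack of the blocks in progress implement the scheduler. Each time-step does at most $B+1$ work. The recourse is therefore $O(B)$ and the time is $O(BLf)$. Since $B=2^{O(K^2)}$, Theorem~\ref{thm:ln} follows. \qed

\part{The $(1+\eps)f$ Approximation}\label{part:f}

\section{The Local Algorithm}

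Let $\rho$ be the least power of two that is at least $\max\{40f^2,2K\}$. For $i\in\mathbb Z$, let $\theta_i=\rho^i$ and $u_i=\delta\theta_i$. Each live element has a dual value $y_e>0$, which is a multiple of $u_i$ whenever $\theta_i\le y_e\le\theta_{i+1}$.

Put $\ld(s)=y(s)$ and $\sk(s)=c(s)-\ld(s)$. Let $\tp(s)$ be the level $j$ with $\theta_j<\max_{e\in s}y_e\le\theta_{j+1}$. If $s$ has no live element, $\tp(s)=-\infty$ and $\theta_{-\infty}=u_{-\infty}=0$.

Each live element has an \emph{owner}, a set containing it. The output $\cF$ consists of the sets that own an element. Each $s\in\cF$ has a level $\lambda(s)$ and a \emph{cap} $\theta_{\lambda(s)+1}$. Let $n_s$ count the elements owned by $s$ whose value is below the cap. Define the \emph{deficit}
\[
x_s=\sk(s)+2\delta\sum_{e\in s}\big(y_e-\theta_{\lambda(s)}\big)^++u_{\lambda(s)}n_s-5\delta c(s).
\]
Postponed repairs are represented by \emph{tickets} $(s,k)$, where $k$ is the level of the ticket. We maintain three invariants.
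\begin{enumerate}
\item[(I1)] Every set satisfies $\ld(s)\le c(s)+u_{\tp(s)}/2$.
\item[(I2)] If $s\in\cF$, all its live elements have $y_e\le\theta_{\lambda(s)+1}$, and those it owns have $y_e\ge\theta_{\lambda(s)}$.
\item[(I3)] If $s\in\cF$, then $x_s$ is at most the sum of $u_k/2$ over its tickets $(s,k)$ with $k\le\lambda(s)$.
\end{enumerate}

\subsection{Basic Moves}

The set $s$ \emph{adopts $e$ at level $i$} by becoming its owner and setting $\lambda(s)=i$.

To \emph{evict at $s$}, let $j=\tp(s)$ and take $e'\in s$ with $y_{e'}>\theta_j$. Let $s$ adopt $e'$ at level $j$, and lower $y_{e'}$ by $u_j$. Then issue four tickets $(s',\lambda(s'))$ for each $s'\in\cF$ containing $e'$. We say that this eviction has level $j$.

To \emph{advance} $e$, let $i$ satisfy $\theta_i\le y_e<\theta_{i+1}$, and apply the first rule that fits.
\begin{enumerate}
\item[(a)] If some $s\in\cF$ containing $e$ has cap $y_e$, make $s$ the owner of $e$.
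\item[(b)] If some $s\ni e$ has $\tp(s)\le i$ and $\sk(s)<u_i$, let $s$ adopt $e$ at level $i$.
\item[(c)] If some $s\ni e$ has $\tp(s)>i$ and $\ld(s)+u_i>c(s)+u_{\tp(s)}/2$, evict at $s$.
\item[(d)] Raise $y_e$ by $u_i$.
\end{enumerate}

\subsection{Updates and Repairs}

\paragraph{Deletion of $e$.} Remove $e$, and issue $2K\rho$ tickets $(s,\lambda(s))$ for each $s\in\cF$ that contained it.

\paragraph{Insertion of $e$.} For each $s\ni e$ let $\beta_s=\max\{\sk(s),\theta_{\tp(s)}\}$. If $s\in\cF$ and its cap is smaller, use the cap instead. Let $i$ be the largest level with $\theta_{i+1}\le\min_s\beta_s$. For each $s\ni e$ in turn, evict at $s$ if $\sk(s)<\theta_i$ and $\ld(s)+\theta_i>c(s)+u_{\tp(s)}/2$. Then set $y_e=\theta_i$, and advance $e$ until it has an owner.

\paragraph{Repairs.} After each update, perform $B=\gamma f^2K\rho$ \emph{repairs}, or fewer if the tickets run out. A repair takes a ticket $(s,k)$ of the highest level. If $s\notin\cF$, or $x_s\le0$, or $k>\lambda(s)$, it discards the ticket. Otherwise it increments $\lambda(s)$ if $n_s=0$, and then advances an element owned by $s$ that is below the cap. The ticket is kept if rule (c) was applied, and discarded otherwise.

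\section{Analysis of the Local Algorithm}

\subsection{Invariants}

Invariant (I1) implies $\ld(s)\le(1+\delta)c(s)$. It also implies the following.
\begin{quote}
$(*)$ After an element of $s$ with value above $\theta_j$ is lowered or deleted, where $j=\tp(s)$, we have $\sk(s)\ge u_j/2$.
\end{quote}
By (I2), the two middle terms of $x_s$ total at most $3\delta\,\ld(s)$. Hence
\begin{equation}\label{eq:x}
x_s>0\quad\Longrightarrow\quad\sk(s)>\delta\,\ld(s).
\end{equation}

\begin{lemma}
The algorithm maintains (I1)--(I3).
\end{lemma}
\begin{proof}
\emph{Adoptions.} Whenever $s$ adopts $e$ at level $i$, we have $\tp(s)\le i$, $y_e\ge\theta_i$ and $\sk(s)<u_i\le\delta\,\ld(s)$. If $s$ was already in $\cF$, then $\lambda(s)\ge i$. In rule (b), this holds because rule (a) did not fit. So (I2) is preserved, and $x_s\le0$ by \eqref{eq:x}. The deficit of the previous owner does not grow.

\emph{Evictions and deletions.} Invariant (I1) is preserved, by $(*)$. An evicted element keeps value at least $\theta_j$. Each $s'\in\cF$ containing it has $\lambda(s')\ge j$, and its deficit grows by at most $2u_j$. A deletion raises $x_s$ by at most $y_e\le K\rho\,u_{\lambda(s)}$. The new tickets cover these increases.

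\emph{Rules (a) and (d).} Rule (a) leaves the deficit of the new owner unchanged. If rule (d) is reached, the failure of (b) and (c) gives (I1), and the failure of (a) gives (I2). Rule (d) lowers the deficit of every output set containing $e$ by at least $(1-2\delta)u_i\ge u_i/2$.

\emph{Repairs.} Suppose $\lambda=\lambda(s)$ is incremented, and $s$ owns $q$ elements, all at the cap. Beforehand, the second term of $x_s$ is at least $2\delta(\theta_{\lambda+1}-\theta_\lambda)q\ge u_{\lambda+1}q$. Afterwards it is zero and the third term is $u_{\lambda+1}q$. So $x_s$ does not grow.

By \eqref{eq:x} we have $\sk(s)>\delta y_e$, so none of the rules (a)--(c) fits with $s$ itself. Rules (a) and (b) therefore remove $e$ from $s$. Thus rules (a), (b) and (d) lower $x_s$ by at least $u_{\lambda(s)}/2\ge u_k/2$, which pays for the discarded ticket.

\emph{Insertions.} A set $s\ni e$ with $\sk(s)<\theta_i$ has $\tp(s)>i$, so $u_{\tp(s)}\ge2\theta_i$. By $(*)$, it has slack at least $\theta_i$ after an eviction at $s$, and after any eviction that changes $\tp(s)$. Hence setting $y_e=\theta_i$ preserves (I1). It respects all caps and increases no deficit.
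\end{proof}

Define $\Psi_s=2(\ld(s)-c(s))^+/u_{\tp(s)}\in[0,1]$, with $\Psi_s=0$ for an empty set. We record three facts.
\begin{itemize}
\item[-] $\Psi_s=0$ after any change of $\tp(s)$, and lowering a dual never increases $\Psi_s$.
\item[-] Rule (d) increases each $\Psi_s$ by at most $2/\rho$.
\item[-] An eviction at $s$ by rule (c) takes $\Psi_s$ from at least $1-2/\rho\ge1/2$ to zero.
\end{itemize}

\begin{lemma}\label{lem:ins}
An insertion raises $y_e$ at most $3K\rho$ times and causes $O(fK)$ evictions.
\end{lemma}
\begin{proof}
At most $K\rho$ raises occur at each level. By the facts above, the raises at $q$ levels are accompanied by at most $2+4Kq$ evictions at each set containing $e$. It suffices to show that $y_e<\theta_{i+3}$ throughout. Let $s$ minimize $\beta_s$, so that $\beta_s<\theta_{i+2}$. All evictions during the insertion have level above $i$.

Suppose $s\in\cF$ has cap $\theta_{i+1}$. Then no eviction touches its elements, and rule (a) stops $e$ at $\theta_{i+1}$ at the latest.

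Otherwise, initially $\sk(s)<\theta_{i+2}$ and $\tp(s)\le i+1$. Only evictions of level $i+1$ touch elements of $s$, and these occur only while $y_e<\theta_{i+1}$. There are at most $5fK$ of them, and they free at most $5f\theta_{i+1}\le\theta_{i+2}$. So $\sk(s)<2\theta_{i+2}-y_e$ at all times. Rule (b) then stops $e$ before it exceeds $2\theta_{i+2}$.
\end{proof}

\subsection{Lifetime Bounds}

Let $\Pi_k$ be the number of tickets of level at least $k$, plus $10f\sum_{s:\tp(s)\ge k}\Psi_s$.

A repair of a ticket of level at least $k$ lowers $\Pi_k$ by at least $1/2$. Indeed, rule (c) issues at most $4f$ tickets and lowers the second term by at least $5f$. In every other case a ticket is discarded, and the second term grows by at most $20f^2/\rho\le1/2$. Moreover, the evictions and tickets caused by such a repair have level \emph{above} $k$.

By Lemma~\ref{lem:ins}, there is $P=O(fK\rho)$ such that an update issues at most $P$ tickets and raises $\Pi_k$ by at most $P$.

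\begin{lemma}\label{lem:tickets}
Let $\nu_k$ be the number of elements with $y_e>\theta_k$. At the end of every time-step there are $O(f(\nu_k+1))$ tickets of level $k$.
\end{lemma}
\begin{proof}
Treat each update and each repair as one action. Let $\tau$ be the last moment between actions at which no ticket had level at least $k$, and let $a$ be the number of updates since $\tau$. Except possibly for the first action after $\tau$, every repair since then served a ticket of level at least $k$. So there are at most $4f+aP$ tickets of level $k$.

At most $f\nu_k(\tau)$ sets had $\tp(s)\ge k$ at $\tau$, so $\Pi_k(\tau)\le10f^2\nu_k(\tau)$. Each of the $a$ updates was followed by $B$ repairs. Hence
\[
aB/2\le10f^2\nu_k(\tau)+O(f)+aP.
\]
An element stops being counted in $\nu_k$ only through a deletion or an eviction of level $k$. Such evictions occurred only in the first action and in insertions. So $\nu_k(\tau)\le\nu_k+1+O(afK)$. Since $f^3K=O(fK\rho)$, the choice of $B$ gives $a=O(f^2(\nu_k+1)/B)$. Thus $aP=O(f(\nu_k+1))$.
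\end{proof}

\subsection{Approximation Factor}

If $\cF$ is empty there is nothing to prove. Otherwise let $\lambda^*$ be the largest level of a set in $\cF$. By (I2), $\theta_{\lambda^*}\le|y|$. Also $\sum_k\theta_k\nu_k\le2|y|$. By (I3) and Lemma~\ref{lem:tickets},
\[
\sum_{s\in\cF}x_s\le\sum_{k\le\lambda^*}O(f(\nu_k+1))\,\delta\theta_k=O(\delta f)|y|.
\]
The definition of $x_s$ gives $(1-5\delta)c(s)\le\ld(s)+x_s$. Therefore $(1-5\delta)c(\cF)\le(1+O(\delta))f|y|$. Summing the loads over an optimal cover shows $|y|\le(1+\delta)\OPT$. So the ratio is $(1+O(\delta))f$.

\subsection{Implementation Details and Update Time}

Only $O(\log nC)$ levels occur. Indeed, a set with slack below half its cost has an element of value above $1/(2n)$, and this applies to every set that adopts or evicts. So every $\beta_s$, and every $\theta_j$ at which an eviction occurs, is at least $1/(2n\rho)$.

Each set keeps, for each level $j$, a list of its elements with values in $(\theta_j,\theta_{j+1}]$, together with their number and sum. It also keeps a bit mask of the nonempty lists. An owner keeps its elements in two lists, one for those at the cap and one for those below it. Its level changes only by one, and only when all its previous elements have the same value, so the two lists are simply exchanged. Tickets are kept in lists by level, with a bit mask.

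A repair or an advance thus takes $O(f)$ time and changes $O(1)$ output sets. The recourse is $O(B)=O(f^4/\eps^2)$ and the update time is $O(fB)$. This proves Theorem~\ref{thm:local}. \qed

\section{The Periodic Algorithm}

Let $\rho=K^2$. Level $j\ge0$ has period $T_j=\rho^{j+1}$ and quota $N_j=K^2T_j$. The top level is the first with $\rho N_j\ge n$.

A \emph{node} $v$ of level $j$ is an interval $[a_v,a_v+T_v)$ of time-steps, where $T_v=T_j$ divides $a_v$. Its \emph{parent} is the node of level $j+1$ containing it. Put $b_v=a_v-5T_v$. Time extends to the past with no updates.

\subsection{Nodes}

During the $T_v$ steps after $b_v$, node $v$ computes a dual vector $z_v$, a collection $X_v$ of sets, and a leftover $R_v$. Its input $V_v$ consists of the elements live at $b_v$ that lie in $R_u$ or were inserted after $b_u$, where $u$ is the parent. A top node takes all elements live at $b_v$. We will have $|R_v|\le N_j$, and hence $|V_v|=O(K^4T_v)$.

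The vector $z_v$ is used with a piecewise linear factor $\varphi_v(t)$. This factor rises from $0$ to $1$ on $[a_v-3T_v,a_v-2T_v]$, equals $1$ until $a_v$, and falls to $0$ on $[a_v,a_v+KT_v]$. It is zero elsewhere.

The \emph{base load} $\Lambda_v(s)$ is $\sum_u\varphi_u(a_v)z_u(s)$, summed over all nodes of higher levels and all earlier nodes of the same level. Node $u$ finishes by $a_u-4T_u$. So the parent, and all nodes that contribute to this sum, have finished by $b_v$.

\paragraph{Water-filling.} Start with $z_v=0$ and all of $V_v$ unfrozen. Repeat the following while more than $N_j$ elements are unfrozen.
\begin{itemize}
\item[-] If a set $s$ with an unfrozen element has $\Lambda_v(s)+z_v(s)\ge c(s)$, add it to $X_v$ and freeze its elements.
\item[-] Otherwise raise all unfrozen elements to the next \emph{threshold}.
\end{itemize}
The first threshold is at most $\delta/n$, and consecutive thresholds have ratio at most $1+\delta$. Let $R_v$ be the elements left unfrozen. Then $X_v$ covers $V_v\setminus R_v$, and $|X_v|\le|V_v|$. The last raise that affects a set $s$ starts with $\Lambda_v(s)+z_v(s)<c(s)$. The last raise of all involves more than $N_j$ elements. Therefore
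\begin{equation}\label{eq:water}
z_v(s)>0\ \Longrightarrow\ \Lambda_v(s)+z_v(s)\le(1+\delta)c(s),\qquad\text{and}\qquad\max_ez_v(e)\le|z_v|/N_j.
\end{equation}

\paragraph{The bottom solution.} At step $t$, let $v$ be the current node of level $0$. There are $O(K^4)$ live elements that lie in $R_v$ or were inserted after $b_v$. Run water-filling on them from scratch, with quota zero and base load $\sum_u\varphi_u(t)z_u(s)$. Call the results $z^t$ and $X^t$.

\subsection{The Output}

Node $v$ is \emph{present} during $[a_v-T_v,a_v+2T_v)$. Its \emph{window} is $W_v=[a_v-2T_v,a_v+3T_v]$.

Call $v$ \emph{minor} if it has a \emph{witness}: a node $u$ of higher level with $W_v\subseteq W_u$ and $c(X_u)\ge\gamma K^5CT_v$. Any witness has finished by $b_v$. Children of minor nodes are minor. A minor node whose parent is not minor is a \emph{frontier} node.

The output always contains $X^t$. The nodes contribute as follows.
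\begin{itemize}
\item[-] A node that is not minor adds $X_v$ during the period before its interval. It removes these copies during the period after its interval.
\item[-] A frontier node does the same with the sets $\sigma(e)$, for all $e$ that are in $V_v$ or are inserted after $b_v$ and before $a_v+T_v$. If $e$ is inserted while $v$ is present, $\sigma(e)$ is added at once.
\item[-] Other nodes add nothing.
\end{itemize}
Pending additions and removals are performed lowest level first, at a rate of $\gamma K^4\min\{\log_2n,\log_22C\}$ per step.

\section{Analysis of the Periodic Algorithm}

\subsection{Recourse and Feasibility}

\begin{lemma}\label{lem:rate}
Only $O(1)$ frontier nodes are present at any time, and every addition and removal is completed within its period.
\end{lemma}
\begin{proof}
Each level has three nodes present at time $t$. Let $v$ be a present frontier node, and $v'$ a present node at least two levels lower. The parent $p$ of $v'$ has $W_p\subseteq[t-6T_p,t+6T_p]\subseteq W_v$. So $p$ is minor, and $v'$ is not a frontier node. This proves the first claim.

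Now spread the tasks of each node evenly over their period. A node then needs $O(K^4)$ tasks per step, so the total is $O(K^4\log n)$.

For the other bound, let $u$ maximize $M=c(X_u)$ among the present nodes that are not minor. Each such node has at most $M$ sets, so those with period at least $M$ need $O(1)$ tasks per step in total. Consider a present node $v$ with $T_v\le M/(\gamma K^5C)$. Since $M=O(CK^4T_u)$, it lies at a lower level than $u$. Also $W_v\subseteq[t-4T_v,t+4T_v]\subseteq W_u$, so $v$ is minor. Only $O(\log2C)$ levels remain.

Thus a fractional schedule exists at the stated rate. Our rule serves the earliest deadline first, so it too meets all deadlines.
\end{proof}

The recourse is therefore $O(K^4\min\{\log n,\log2C\})$.

For feasibility, follow the nodes containing $t$ from the top down. By induction, a live element that is not covered by the sets $X$ of a node $v$ and its ancestors lies in $R_v$ or was inserted after $b_v$. Such elements are covered by the frontier node on this path if there is one, and by $X^t$ otherwise.

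\subsection{Approximation Factor}

Let $y^t=z^t+\sum_v\varphi_v(t)z_v$.

\begin{lemma}\label{lem:slow}
Every set satisfies $y^t(s)\le(1+O(\delta))c(s)$. If $s\in X^t$, or $s\in X_v$ with $t\in W_v$, then $y^t(s)\ge(1-O(\delta))c(s)$.
\end{lemma}
\begin{proof}
Among $K/2$ consecutive nodes of one level, take the last node $v$ with $z_v(s)>0$. The earlier ones have factor at least $1/2$ at time $a_v$. By \eqref{eq:water}, their values $z_u(s)$, together with $z_v(s)$, sum to at most $2(1+\delta)c(s)$. So any $O(K)$ consecutive nodes have total load $O(c(s))$.

It follows that the load of level $j$ on $s$ changes by $O(c(s)/T_j)$ per step. Within $KT_j$ steps, the load of all levels above $j$ therefore changes by $O(Kc(s)/\rho)=O(\delta)c(s)$.

For the upper bound, if $z^t(s)>0$ then \eqref{eq:water} applies directly. Otherwise take the lowest level that loads $s$ at time $t$, and its last node $v$ that does so. Then $a_v-3T_v\le t\le a_v+KT_v$. Every earlier node $u$ of this level has $\varphi_u(t)\le\varphi_u(a_v)+3\delta$. Hence $y^t(s)\le\Lambda_v(s)+z_v(s)+O(\delta)c(s)$, and \eqref{eq:water} applies.

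The lower bound is immediate for $X^t$. If $t\in W_v$, then $v$ and every earlier node $u$ of its level have $\varphi_u(t)\ge\varphi_u(a_v)-3\delta$. Hence $y^t(s)\ge\Lambda_v(s)+z_v(s)-O(\delta)c(s)$.
\end{proof}

If $\varphi_v(t)>0$, at most $(K+5)T_v$ elements of $V_v$ have been deleted. By \eqref{eq:water}, they carry an $O(\delta)$ fraction of $z_v$. The live part of $y^t$ is nearly dual feasible, so $|y^t|\le(1+O(\delta))\OPT$. By Lemma~\ref{lem:slow}, the union of $X^t$ and all $X_v$ with $t\in W_v$ costs at most $(1+O(\delta))f\cdot\OPT$.

It remains to count the frontier nodes. A present frontier node $v$ with witness $u$ holds $O(K^4T_v)$ sets. They cost at most $\delta c(X_u)$, which is $O(\delta)f\cdot\OPT$ because $t\in W_u$. By Lemma~\ref{lem:rate}, the ratio is $(1+O(\delta))f$.

\subsection{Implementation Details and Update Time}

A node obtains $V_v$ from $R_u$ and a time-stamped log of the updates. A top node uses the input of its predecessor in place of $R_u$. Testing whether a node is minor takes $O(\log n)$ time, spread over its period.

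As thresholds, use the binary numbers with $\log_2K+1$ significant bits. Keep each set in the bucket of the threshold at which it would become tight if nothing more were frozen. Freezing an element moves at most $f$ sets. The next nonempty bucket is found in $O(K)$ time from a bit mask, so the other raises are skipped. Given the base loads, water-filling takes $O(fK|V_v|)$ time.

For the base loads, let $u$ be a node of level $j$. On its interval, the load of the levels $\ge j$ on a set is an affine function of time. Node $u$ tabulates this function for every set that meets $R_u$ or contains an element inserted after $b_u$. An entry is the sum of the parent's entry and $O(K)$ terms from level $j$, all of which are available by step $a_u-T_u$.

The table is filled during the following $T_u/2$ steps. From step $a_u-T_u$ until the end of the interval, each insertion also adds the entries for its own sets at once, from the top level down. The table is complete before any child or bottom computation needs it, and then gives each base load in $O(K)$ time.

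Each level thus takes $O(fK^5)$ time per step, and there are $O(\log n)$ levels. This proves Theorem~\ref{thm:periodic}. \qed

\end{document}
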